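\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IR}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bt}{\boldsymbol\tau}
\newcommand{\be}{\boldsymbol\eta}
\newcommand{\eps}{\varepsilon}
\newcommand{\capa}{\operatorname{cap}}

\title{On the scaling limit of critical interlacement percolation\\ in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

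\begin{document}
\maketitle

\begin{abstract}
We consider the vacant set of random interlacements on $\IZ^d$ at its critical level $u_*$, for $d$ large and fixed. Sznitman [\emph{Ann. Probab.} \textbf{39} (2011) 70--103] proved that $u_*$ behaves to leading order as on a regular tree. We show that the tree-like behavior extends to the critical clusters themselves: after rescaling they converge, as random measures, to super-Brownian motion. We also obtain sharp mean-field asymptotics for the volume tail, the susceptibility and the correlation length, and we determine the Fourier transform of the two-point function uniformly up to $u_*$. The model does not satisfy the van den Berg--Kesten inequality. The proof derives an exact convolution equation from estimates that are each allowed to lose a polynomial factor.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Random interlacements describe, on the microscopic scale, how a random walk cuts a large graph into pieces. On $\IZ^d$, $d\ge3$, their complement, the vacant set, percolates below a level $u_*\in(0,\infty)$ and not above it \cite{Sz10,SS09}, and this transition is sharp \cite{DGRST}. Sznitman \cite{Sz11a,Sz11b} showed that $u_*\sim\log d$ as $d\to\infty$, as is the case on the $2d$-regular tree \cite{Te09}. He asked whether the analogy with high-dimensional Bernoulli percolation goes further; see Remark 4.1 of \cite{Sz11b}. Our aim is to show that, in a fixed large dimension, it holds at the critical point itself and up to the scaling limit.

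The interlacement at level $u$ is a Poisson cloud of doubly infinite random walk trajectories, whose intensity is proportional to $u$. The set $\cV^u$ of unvisited sites satisfies
\begin{equation}
\IP[K\subseteq\cV^u]=e^{-u\capa(K)}\qquad\text{for finite }K\subseteq\IZ^d,
\end{equation}
and its correlations decay like $|x|^{2-d}$. Let $\IP^0_u$ be the law conditioned on $0\in\cV^u$, let $\cC$ be the component of the origin in $\cV^u$, and let $d_\cC(x)$ be the graph distance from $0$ to $x$ in $\cC$. We record the cluster at scale $R$ by the measure
\begin{equation}
\mu_R=R^{-4}\sum_{x\in\cC}\delta_{(d_\cC(x)/R^2,\;x/R)}\qquad\text{on }\IR_+\times\IR^d.
\end{equation}

Given $\beta,\kappa>0$, let $(P_t)$ be the semigroup of Brownian motion with covariance $\kappa t\,\mathrm{Id}$. Let $\mathbf N$ be the canonical measure, at the origin, of super-Brownian motion $(X_t)$ with this motion and branching mechanism $\beta z^2$, and put $\mu(dt,dx)=dt\,X_t(dx)$. We use the following description \cite{Dy91,LG99}. If $\phi\ge0$ is bounded and vanishes for large $t$, then $\mathbf N[1-e^{-\langle\mu,\phi\rangle}]=v(0,0)$, where $v$ is the unique bounded solution, vanishing for large $t$, of
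\begin{equation}\label{mild}
v(t,x)=\int_0^\infty P_s\big[(\phi-\beta v^2)(t+s,\cdot)\big](x)\,ds .
\end{equation}

\begin{theorem}\label{main}
There is $d_0$ such that for each $d\ge d_0$ there are $\alpha,\beta,\kappa>0$ with the following properties. At level $u_*$ the cluster $\cC$ is almost surely finite, and for every bounded Lipschitz function $\phi\ge0$,
\begin{equation}\label{limit}
\lim_{R\to\infty}R^2\,\IE^0_{u_*}\big[1-e^{-\langle\mu_R,\phi\rangle}\big]=\alpha\,\mathbf N\big[1-e^{-\langle\mu,\phi\rangle}\big].
\end{equation}
In particular,
\begin{equation}\label{tail}
\IP^0_{u_*}[|\cC|\ge n]\sim\frac{\alpha}{\sqrt{\pi\beta n}}\qquad\text{as }n\to\infty,
\end{equation}
and the law of $\mu_R$ given $|\cC|\ge R^4$ converges weakly to $\mathbf N[\,\cdot\mid\langle\mu,1\rangle\ge1]$.
\end{theorem}

The proof also describes the approach to $u_*$. Put $G_u(x)=\IP^0_u[x\in\cC]$, $\chi(u)=\sum_xG_u(x)$ and $\xi(u)^2=\chi(u)^{-1}\sum_x|x|^2G_u(x)$, and let $\widehat D(k)=d^{-1}\sum_i\cos k_i$.

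\begin{theorem}\label{second}
For $d\ge d_0$, uniformly in $u_*<u\le u_*+\frac12$ and $k\in[-\pi,\pi]^d$,
\begin{equation}\label{infra}
\sum_xG_u(x)e^{ik\cdot x}=\frac{1+O(d^{-1/4})}{1-e^{u_*-u}\widehat D(k)} .
\end{equation}
As $u\downarrow u_*$, both $(u-u_*)\chi(u)$ and $(u-u_*)\xi(u)^2$ have limits in $(0,\infty)$. Moreover, $2d\,\IP[0\in\cV^{u_*}]=1+O(d^{-3/4})$, and $\IP^0_u[|\cC|=\infty]\le c(d)(u_*-u)$ for $u\le u_*$.
\end{theorem}

Thus $\gamma=1$, $\nu=1/2$, $\delta=2$, and $\eta=0$ in the Fourier sense. The value of $d_0$ given by our proof is very large; Remark \ref{open} lists what we do not prove.

For Bernoulli percolation, mean-field behavior in high dimension is due to Hara and Slade \cite{HS90}, who also conjectured the super-Brownian limit \cite{HS00}. That limit was established for spread-out oriented percolation in \cite{HS03}, and recently without orientation by Blanc-Renaudie and Hutchcroft \cite{BH26}; see also \cite{CCHS}. Alternatives to the lace expansion are developed in \cite{BR26,DMPS}. Among models with correlations of order $|x|^{2-d}$, critical exponents are known for the free field on the metric graph, which has an exact structure \cite{DPR,CD}. For the vacant set, the critical window is known on random regular graphs \cite{CT}. We are not aware of an earlier scaling limit for critical vacant clusters on $\IZ^d$.

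Some comments on the proof may be helpful. Conditioning a set to be vacant makes its surroundings more vacant, so the van den Berg--Kesten inequality fails. The attraction is moreover unstable. The capacity of a large box is much smaller than its volume, and so the expected number of vacant self-avoiding paths grows exponentially with their length at every level. We therefore do not attempt sharp diagrammatic bounds. We use one approximate inequality, Lemma \ref{bk}, and each use costs a power of the scale. The exponent of this loss does not depend on $d$, whereas the decay exponents can be made as large as we like.

The first step shows that long vacant paths do not come back near themselves. The second concerns the breadth-first exploration of a cluster, continued from an arbitrary past of size $v$. After $v^{40}$ generations it splits into independent explorations with pasts of size at most $v^{1/2}$, except on an event of probability a high negative power of $v$. We iterate this, and restart all explorations at the first time the splitting fails. The result is an exact convolution equation. Fourier analysis of this equation returns the hypotheses of the first step on a time interval twice as long, and an induction closes the argument.

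Several ideas come from elsewhere. Lemma \ref{bk} is a Poisson version of the splitting argument of \cite{BK}. Expanding in the dependence on the past follows van der Hofstad and Holmes \cite{HH}, and the induction on time with nested parameter intervals follows \cite{HS02}. Multiscale arguments with polynomial room of this kind appear in work of Elboim and Sly \cite{ES} and of Elboim and Kozma \cite{EK}. The entropy bound \eqref{entropy} is the method of \cite{DM,Hu22}. Apart from the definition of the model, the only result on interlacements that we use is Theorem 1.2(i) of \cite{DGRST}: for $u>u_*$, the probability that $\cC$ reaches distance $R$ decays as a stretched exponential in $R$. In particular,
\begin{equation}\label{sharp}
\chi(u)<\infty\qquad\text{for }u>u_* .
\end{equation}

Section \ref{s1} contains notation and two correlation inequalities. Section \ref{s2} bounds volumes and excludes long circuits. Section \ref{s3} introduces the explorations and their splitting. In Section \ref{s4} we derive the convolution equation and prove Theorem \ref{second}, and in Section \ref{s5} we prove Theorem \ref{main}. Two random walk estimates are deferred to the Appendix.

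We end with our convention for constants. The letter $C$ denotes numerical constants, which may change from line to line and depend on no parameter. We fix an integer $b$ that is large compared with all of them, and set
\begin{equation}\label{param}
Q=b^2,\qquad\eps=b^{-3},\qquad L=b^4,\qquad a=b^8 .
\end{equation}
The letter $c$ denotes positive constants that may depend on $b$. Any further dependence is displayed, as in $c(j)$. Throughout, $d\ge d_0$, where $d_0$ is large in terms of $b$.

\section{Notation and two correlation inequalities}\label{s1}

We write $|\cdot|$ and $|\cdot|_1$ for the Euclidean and $\ell^1$-norms, and $B_1(x,r)$ for $\ell^1$-balls. For $U\subseteq\IZ^d$, the set $\overline U$ consists of $U$ and its neighbors. A path is a finite nearest-neighbor sequence, possibly reduced to one site. We write $\widehat f(k)=\sum_xf(x)e^{ik\cdot x}$, and integrate in $k$ against the uniform probability on $[-\pi,\pi]^d$.

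Let $D$ be the step distribution of simple random walk, and put
\[
g=\sum_{n\ge0}D^{*n},\qquad g^*=g\,1_{\IZ^d\setminus\{0\}},\qquad\bar g(x)=\sum_{|y|_1\le1}g^*(x+y).
\]
By Lemma \ref{A1},
\begin{gather}
\int(1-|\widehat D|)^{-j}\,dk\le c(j),\qquad\int\widehat D^{2j}\,dk\le c(j)\,d^{-j}\qquad\text{when }d>2j,\label{rw1}\\
g(0)\le1+\frac cd,\qquad\sup_{x\ne0}\bar g(x)\le\frac cd,\qquad\sup_x\,(\bar g*g^*)(x)\le\frac cd,\qquad\sum_x\bar g(x)^2\le c.\label{rw2}
\end{gather}

Under $\IP$, let $\omega$ be the Poisson process of intensity $u\nu$ on the space of doubly infinite trajectories modulo time shift \cite{Sz10}. A set is \emph{vacant} if it is contained in $\cV=\cV^u$, the set of sites that $\omega$ does not visit. If $W_K$ is the set of trajectories visiting $K$, then $\nu(W_K)=\capa(K)$. Since $\capa\{x\}=1/g(0)$ and $\capa\{x,y\}=2/(g(0)+g(x-y))$,
\begin{equation}\label{pair}
\nu(W_x)\le1,\qquad\nu(W_x\cap W_y)\le2g(x-y).
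\end{equation}
We write $\IP^K$ for the law of $\omega$ with the trajectories of $W_K$ deleted, that is, for $\IP$ conditioned on $K$ being vacant. The Harris inequality, the Mecke formula and the derivative formula for Poisson processes can be found in \cite{LP}.

Let $\lambda(u)=2d\,\IP^0[e_1\in\cV]$. Then $\lambda(u)=2d\,e^{-\gamma_du}$ with $\gamma_d=1+O(1/d)$. Unless stated otherwise, $u$ belongs to the interval
\begin{equation}
I=\{u:\ \tfrac12\le\lambda(u)\le1+d^{-1/2}\}.
\end{equation}
There $u\le2\log d$ and $p:=\IP[0\in\cV]\le\lambda/2d$. Bonferroni's inequality, \eqref{rw2} and \eqref{pair} give
\begin{equation}\label{smallsets}
\IP[S\subseteq\cV]\le p^{|S|}e^{cu|S|^2/d}\le2p\,(2d)^{1-|S|}\qquad\text{if }1\le|S|\le d^{1/4}+1.
\end{equation}
Our basic quantity is $\tau_n(x)=\IP^0[x\in\cC,\ d_\cC(x)=n]$. By \eqref{smallsets},
\begin{equation}\label{short}
\tau_n\le2D^{*n}\qquad\text{for }n\le d^{1/4}.
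\end{equation}

\begin{lemma}\label{bk}
Let $K$ be finite and let $\mathcal A$ be a family of $j$-tuples $(S_1,\dots,S_j)$ of finite sets. Assume that, with $S_0=K$, every tuple satisfies
\begin{equation}\label{inter}
u\sum_{0\le i<l\le j}\nu(W_{S_i}\cap W_{S_l})\le1 .
\end{equation}
If $\mathcal A_i$ is the family of $i$-th components, then
\[
\IP^K[\text{all sets of some tuple of $\mathcal A$ are vacant}]\le e\prod_{i=1}^j\IP[\text{some set of $\mathcal A_i$ is vacant}].
\]
\end{lemma}

\begin{proof}
We may assume that $\mathcal A$ is finite. For $s\in[0,1]$, take independent Poisson processes $\omega$ of intensity $su\nu$ and $\omega_0,\dots,\omega_j$ of intensity $(1-s)u\nu$. Let $F$ be the event that, for some tuple, $\omega+\omega_i$ misses $S_i$ for each $0\le i\le j$, and let $f(s)$ be its probability. Then
\[
f'(s)=u\int\nu(dw)\,\IE\Big[\sum_i1\{\text{adding $w$ to $\omega_i$ destroys $F$}\}-1\{\text{adding $w$ to $\omega$ destroys $F$}\};\,F\Big].
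\]
On $F$, fix a tuple that realizes it. If adding $w$ to $\omega_i$ destroys $F$, then $w\in W_{S_i}$, and adding $w$ to $\omega$ destroys $F$ as well. The integrand is thus at most the number of pairs $i<l$ with $w\in W_{S_i}\cap W_{S_l}$. Hence $f'\le f$ and $f(1)\le ef(0)$. Divide by $\IP[K\subseteq\cV]$.
\end{proof}

To check \eqref{inter} we use the symmetric sets
\begin{equation}
\cN_n=\{0\}\cup\{x:\bar g(x)>n^{-3}\},\qquad|\cN_n|\le cn^6,
\end{equation}
where the bound comes from \eqref{rw2}. Two sets $S,V$ are \emph{$n$-apart} if $(S-V)\cap\cN_n=\varnothing$. In that case, by \eqref{pair},
\begin{equation}\label{apart}
\nu(W_K\cap W_S)\le2|V||S|\,n^{-3}\qquad\text{for every }K\subseteq\overline V\text{ disjoint from }S.
\end{equation}
Put $n_0=(\log d)^2$. For $n\ge n_0$, condition \eqref{inter} therefore holds when $V,S_1,\dots,S_j$ are pairwise $n$-apart, have at most $cn$ sites in total, and $K\subseteq\overline V$ is disjoint from the $S_i$.

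\begin{lemma}\label{cond}
For each $x$, let $\mathcal S_x$ be a family of finite sets and let $Y_x\ge0$ be a decreasing function of $\omega$. If $X$ is the set of $x$ for which some member of $\mathcal S_x$ is vacant, then
\[
\IE^K\Big[\sum_{x\in X}Y_x\Big]\le\IE^K[|X|]\ \sup_{x,\;S\in\mathcal S_x}\IE^{K\cup S}[Y_x].
\]
\end{lemma}

\begin{proof}
Enumerate $\mathcal S_x$. The event that $S$ is its first vacant member is the intersection of $\{S\subseteq\cV\}$ with an increasing event. Apply the Harris inequality under $\IP^{K\cup S}$, and sum over $S$ and $x$.
\end{proof}

\section{Volume bounds and the absence of long circuits}\label{s2}

In this section and the next we fix $u\in I$ and an integer $T\ge1$, and we assume that
\begin{equation}\label{HT}
\widehat\tau_n(0)\le n\log d,\qquad|\widehat\tau_n(k)|\le\frac{\log d}{n^{b}\,(1-|\widehat D(k)|)^{b+1}}\qquad\text{for }1\le n\le T.\tag{H$_T$}
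\end{equation}
No constant will depend on $T$. The main result of the section is Proposition \ref{circuits}.

For finite sets $V\subseteq K\subseteq\overline V$, let $\cC_t(K,V)$ be the set of sites reached from $V$ by a vacant path of at most $t$ steps that avoids $K\setminus V$. Let $\cC_t(x)$ be the set of sites reached from $x$ by a vacant path of at most $t$ steps. Given also a finite symmetric set $\cJ\ni0$, let $\cB(x)$ be the set of sites reached from $x$ by three successive vacant paths of at most $t$ steps each, with a jump in $\cJ$ between consecutive paths. Note that $\cC_t(x)\subseteq\cB(x)$, and that $y\in\cB(x)$ exactly when $x\in\cB(y)$.

\begin{lemma}\label{vol}
Let $t\le5T$ and $n\ge\max(n_0,t,|V|,|\cJ|)$. For $j\ge1$,
\begin{equation}\label{volume}
\IE^K[|\cC_t(K,V)|^j]+\IE[|\cB(0)|^j]\le c(j)\,n^{Cj}.
\end{equation}
If $F_x$, $x\in\IZ^d$, are the translates of an event $F_0$, then for $j\ge0$,
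\begin{equation}\label{reroot}
\IE\big[|\cB(0)|^j;\ F_x\text{ occurs for some }x\in\cB(0)\big]\le c(j)\,n^{C(j+1)}\,\IP[F_0]^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let first $t\le T$, and put $U=V+\cN_n$. A site of $\cC_t(K,V)\setminus U$ is reached by a vacant path that starts in $\overline U$ and avoids $U\cup K$. By Lemma \ref{bk} and \eqref{HT},
\[
\IE^K[|\cC_t(K,V)|]\le|U|+e\,|\overline U|\,p\sum_{s\le t}\widehat\tau_s(0)\le n^{10}.
\]
There is no loss of a factor $d$, because $(2d+1)p\le2$.

The rest of \eqref{volume} follows from Lemma \ref{cond}. Conditioning on a further vacant path $S$ replaces $(K,V)$ by $(K\cup S,V\cup S)$, and thus increases $|V|$ by at most $n+1$. Four applications extend the first moment bound to $t\le5T$. Likewise $\IE^S[|\cC_t(x)|]\le(|S|+n)^C$ for all $S$ and $x$, and two applications give $\IE^S[|\cB(0)|]\le(|S|+n)^C$. Then $j-1$ more applications give the $j$-th moments.

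By translation invariance and the symmetry of $\cB$, the event in \eqref{reroot} has probability at most $\IE[|\cB(0)|;F_0]$. Two uses of the Cauchy--Schwarz inequality give \eqref{reroot}.
\end{proof}

A \emph{circuit} is either a self-avoiding path $\gamma$, or a pair $(\gamma,\gamma')$ of disjoint self-avoiding paths. In the first case its \emph{jump} is the difference between the endpoints of $\gamma$. In the second case its two jumps are the difference between the starting points and the difference between the terminal points. Its \emph{root} is the starting point of $\gamma$, and its \emph{size} is its number of sites. Let $q(n)$ be the supremum, over all prescriptions of the jumps, of the probability that there is a vacant circuit of size $n$ with root $0$ and these jumps.

\begin{proposition}\label{circuits}
For $n_0\le n\le5T$, we have $q(n)\le(dn)^{-a}$.
\end{proposition}

\begin{proof}
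There are at most $n(2d)^{n-1}\sup_{s\ge n-2}\|D^{*s}\|_\infty$ circuits of size $n$ with given root and jumps. For $n\le d^{1/4}$ the claim thus follows from \eqref{smallsets} and \eqref{rw1}. We now take $n>d^{1/4}$, assume the claim for smaller sizes, and show that $q(n)\le n^{-5a}$. This suffices, since $d<n^4$.

Fix the jumps. Let $M=\lceil n^{1/40}\rceil$ and $\cN=\cN_n$. Let $\cJ$ consist of $\overline{\cN+\cN}$, the prescribed jumps and their opposites, so that $|\cJ|\le n^{17}$. We use $\cB$ with this set $\cJ$ and $t=n$. In this proof, ``apart'' means $n$-apart.

Let $\Gamma$ be a vacant circuit of size $n$ with root $0$ and the prescribed jumps. Note that $\Gamma\subseteq\cB(0)$. A \emph{subcircuit} of $\Gamma$ is a circuit with jumps in $\cJ$ whose paths are subpaths of those of $\Gamma$, in either direction. It is \emph{small} if its size lies in $[M,M^2]$. We distinguish two cases.

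\medskip\noindent\emph{Case 1: no set of at most $M^{15}$ sites meets all small subcircuits.} Put $j=4000$. A small subcircuit is $M^2$-apart from all but $cM^{14}$ sites. We can therefore choose greedily $2j$ small subcircuits that are pairwise $M^2$-apart. We keep $j$ of them that meet the same path of $\Gamma$, say $\gamma$, and call them \emph{objects}.

Two objects are \emph{adjacent} if they contain sites whose difference lies in $\cJ$. As long as the adjacency graph is disconnected, take a shortest subpath of $\gamma$ that joins the $\cN$-neighborhoods of two different components. It has at least three sites, since otherwise the two components would be adjacent. By minimality its interior is apart from all objects, and it is adjacent to both components. We add this interior as a new object. After at most $j-1$ additions the graph is connected. By \eqref{apart}, the objects satisfy \eqref{inter} with $K=\varnothing$.

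Let $F_0$ be the event that there is a connected system of this kind containing the origin. To be precise, it consists of $j$ vacant circuits with jumps in $\cJ$ and size in $[M,M^2]$, and of at most $j-1$ vacant paths of at most $n$ sites, and it satisfies \eqref{inter}. Fix a spanning tree of the adjacency graph, and for each of its edges a pair of sites witnessing adjacency. Apply Lemma \ref{bk}, and then sum over these sites using translation invariance. Each edge contributes a factor $|\cJ|$, and each object contributes at most
\[
\IE\big[|\cB(0)|^{2j};\ \text{a vacant object of this type contains }0\big].
\]
This is at most $n^C$ for a path. For a circuit it is at most $n^C(M^2|\cJ|^2M^{-a})^{1/4}$, by \eqref{reroot} and the induction hypothesis. Hence $\IP[F_0]\le n^CM^{-1000a}$. By \eqref{reroot} again, Case 1 has probability at most $n^CM^{-250a}\le n^{C-6a}$.

\medskip\noindent\emph{Case 2: some set $E$ of at most $M^{15}$ sites meets all small subcircuits.} If some subcircuit of size at least $M$ avoids $E$, let $\Gamma'$ be one of minimal size, so that $|\Gamma'|>M^2$, and let $E'$ consist of any one of its sites. Otherwise let $\Gamma'=\Gamma$ and $E'=E\cap\Gamma$. Either way,
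\begin{equation}\label{clean}
\text{every subcircuit of $\Gamma'$ of size at least $M$ meets $E'$.}
\end{equation}
Removing $E'$ cuts the paths of $\Gamma'$ into \emph{strands}. The strands and the sites of $E'$ partition $\Gamma'$ into at most $r=2|E'|+2$ pieces.

Consider the longest strand, and write it as $(x_s)$. By \eqref{clean}, $x_s-x_{s'}\notin\cJ$ whenever $|s-s'|\ge M-1$. Moreover, the sites of this strand that are not apart from a given other piece lie in an interval of fewer than $M$ sites. Indeed, the first and last of them determine a subcircuit avoiding $E'$. It has two paths if the other piece is a strand, and it has one path, with jump in $\cN+\cN$, if the other piece is a site of $E'$. Consequently the strand contains an interval $\Sigma$ that is apart from all other pieces and has at least $|\Gamma'|/r^2-M\ge M^2/20$ sites.

Put $j=30a$, and choose indices $s_0<\dots<s_j$ with spacing $3M$, all at distance more than $M$ from the ends of $\Sigma$. For each $i$, let $t_i$ be the largest index such that $x_{t_i}-x_{s_i'}\in\cN$ for some $s_i'\le s_i$, and fix such an $s_i'$. Then
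\[
s_i-M<s_i'\le s_i\le t_i<s_i+M,\qquad x_{t_i+1}-x_{s_i'}\in\cJ .
\]
For $1\le i\le j$, let $S_i$ be the subpath with indices in $(t_{i-1},s_i']$; it has between $M$ and $3M$ sites. Let $S'$ be what remains of $\Gamma'$ after removing the indices in $(s_0',t_j]$. By construction $S',S_1,\dots,S_j$ are pairwise apart, and $S'$ witnesses that $x_{s_0'}\in\cB(x_{t_j+1})$.

Let $F_0$ be the event that there is such a closed chain with $x_{t_j+1}=0$. Let $f(x)$ be the probability that some vacant self-avoiding path with between $M$ and $3M$ sites joins $0$ to $x$. Lemma \ref{bk} and a sum over the endpoints give
\begin{equation}\label{chain}
\IP[F_0]\le e\,\IE[|\cB(0)|]\,|\cJ|^{j+1}\,\|f^{*j}\|_\infty .
\end{equation}
We have $f\le f_1+f_2$, where $f_1=\sum_{\sqrt M\le s\le3M}\tau_s$, and $f_2(x)$ is the probability that the event defining $f(x)$ occurs with $d_\cC(x)<\sqrt M$. In the latter case the sites of a geodesic from $0$ to $x$ cut the long path into fewer than $\sqrt M$ arcs. The longest arc, together with a piece of the geodesic, forms a cycle. This cycle is a circuit with a unit jump and size in $[\sqrt M/2,4M]$. By \eqref{reroot} and the induction hypothesis, $\|f_2\|_1\le n^CM^{-a/8}$.

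Since $3M\le T$, \eqref{HT} gives $|\widehat f_1|\le n^CM^{-b/2}(1-|\widehat D|)^{-b-1}$. Hence, by \eqref{rw1},
\[
\|f^{*j}\|_\infty\le\int\big(|\widehat f_1|+\|f_2\|_1\big)^j\,dk\le c\,(n^CM^{-b/2})^j .
\]
As $b$ is large compared with $C$, \eqref{chain} yields $\IP[F_0]\le n^{-j}$. By \eqref{reroot}, Case 2 has probability at most $n^{C-7a}$. The two cases together give $q(n)\le n^{-5a}$.
\end{proof}

\section{Explorations and their splitting}\label{s3}

We now show that the exploration of a cluster forgets its past. The estimates needed later are collected in Proposition \ref{split}.

A \emph{history} is a quadruple $H=(Z,V,K,A)$ of subsets of $\IZ^d$, with $V$ finite and $Z\subseteq V\subseteq K\subseteq\overline V$. We think of $Z$ as the active sites, $V$ as the cluster found so far, $K$ as the tested sites, and $A$ as the sites known to be blocked. The \emph{exploration} from $H$ is the Markov chain $H_t=(Z_t,V_t,K_t,A_t)$ with $H_0=H$ and the following step. Put $K_{t+1}=K_t\cup\overline{Z_t}$, and take a Poisson sample of intensity $u\nu$ on
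\[
\Delta_t=W_{K_{t+1}}\setminus W_{K_t}.
\]
Add the ranges of the sampled trajectories to $A_t$ to obtain $A_{t+1}$, and put
\[
Z_{t+1}=K_{t+1}\setminus(K_t\cup A_{t+1}),\qquad V_{t+1}=V_t\cup Z_{t+1}.
\]
The sites of $Z_t$ are the \emph{vertices of generation $t$}. The \emph{parent} of $x\in Z_{t+1}$ is its first neighbor in $Z_t$, for a fixed order of the unit vectors.

We take the samples from a configuration $\omega$ of law $\IP^K$, and write $\IP_H$ for the resulting law. An ancestral line is then a vacant self-avoiding path that starts in $V$ and afterwards avoids $K$. In particular $V_t\subseteq\cC_t(K,V)$. For the \emph{trivial history} $H^0=(\{0\},\{0\},\{0\},\varnothing)$ we have $Z_t=\{x\in\cC:d_\cC(x)=t\}$.

Put $v_0=\lceil d^\eps\rceil$. The \emph{size} $|H|$ is the least integer $v\ge v_0$ such that
\begin{equation}
|V|\le v,\qquad V\subseteq B_1(0,v),\qquad|A\cap B_1(0,r)|\le d^4vr^3\quad\text{for all integers }r\ge v.
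\end{equation}
We only consider histories of finite size.

\medskip\noindent\emph{The splitting.} Let $N\ge1$ and $0\le m\le N$ be integers. At time $N$ we attach to each $y\in Z_{N-m}$ a history $H^y_N$ as follows:
\begin{itemize}
\item $V^y_N$ consists of $y$ and its descendants up to generation $N$, and $Z^y_N=V^y_N\cap Z_N$;
\item $K^y_N=V^y_N\cup\overline{V^y_N\setminus Z^y_N}$, which is a subset of $K_N$;
\item $A^y_N$ is the union of the ranges of the trajectories that were sampled at some step $t<N$ and visit $K^y_N\cap(K_{t+1}\setminus K_t)$. We say that these trajectories are \emph{used by $y$}.
\end{itemize}
When $m=0$, $H^y_N$ is the translate of $H^0$ by $y$. The size of a history with superscript $y$ is always measured after translation by $-y$.

We run an exploration $(H^y_t)_{t\ge N}$ from each $H^y_N$, with sample spaces $\Delta^y_t$. Let $\sigma>N$ be the first time $t$ at which it is false that $Z_t$ is the disjoint union of the $Z^y_t$, with the same parents. For $N\le t\le\sigma$ we then have $K_t=K_N\cup\bigcup_yK^y_t$.

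The explorations are coupled as follows. Order the sites $y$, and let $\omega^y$, $y\in\IZ^d$, be independent Poisson processes of intensity $u\nu$, independent of $\omega$. At a step $t<\sigma$, exploration $y$ takes its sample from $\omega$ on
\[
(\Delta_t\cap\Delta^y_t)\setminus\bigcup_{y'<y}\Delta^{y'}_t ,
\]
and from $\omega^y$ on the rest of $\Delta^y_t$. Each trajectory of $\omega$ in $\Delta_t$ is thus used by exactly one $y$. At steps $t\ge\sigma$, exploration $y$ only uses $\omega^y$. In this way every exploration, including the original one, is a Markov chain for the joint filtration $(\mathcal F_t)$. The explorations $(H^y_t)$ are conditionally independent given $\mathcal F_N$.

For $N\le t\le\sigma$, define
\[
F^y_t=(K_N\setminus K^y_N)\cup\bigcup_{y'\ne y}K^{y'}_t .
\]
Let $O^y_t$ be the union of $F^y_t$ and of the ranges of the trajectories of $\omega$ that were sampled before time $t$ and not used by $y$. Each of these trajectories visits $F^y_t$.

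\begin{lemma}\label{crit}
If $\sigma=t+1$, there are $y$ and $x\in\overline{Z^y_t}$ for which one of the following holds:
\begin{itemize}
\item[(I)] $x\in Z^y_{t+1}$ and $x\in A\cup O^y_{t+1}$;
\item[(II)] $x\in Z_{t+1}$, and some trajectory of $\omega^y$ visits both $x$ and $F^y_{t+1}\setminus\{x\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume that neither occurs. Let $x\in Z^y_{t+1}$. Then $x$ lies outside $A$ and outside $K^y_t\cup F^y_{t+1}\supseteq K_t$. No trajectory of $\omega$ visits it, whether used by $y$ or not. So $x\in Z_{t+1}$. As $x\notin K^{y'}_{t+1}$ for $y'\ne y$, it has the same parent in both explorations and lies in no other $Z^{y'}_{t+1}$.

Conversely, let $x\in Z_{t+1}$, and let $y$ be the first site with $x\in\overline{Z^y_t}$. If $x\notin Z^y_{t+1}$, then $x$ lies on a trajectory of $\omega^y$ used at some step $s\le t$. This trajectory visits $K_s\setminus K^y_s$, or $K^{y'}_{s+1}$ for some $y'<y$. These sets are contained in $F^y_{t+1}$ and do not contain $x$, so (II) holds. Hence $x\in Z^y_{t+1}$, and $\sigma\neq t+1$.
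\end{proof}

\begin{lemma}\label{sizes}
For $N\le t\le2T$ and $j\ge1$,
\begin{equation}\label{mom}
\IE_H\Big[\Big(|H_t|+\sum_y|H^y_t|\Big)^j\Big]\le c(j)\,(|H|+t)^{Cj}.
\end{equation}
\end{lemma}

\begin{proof}
Call a site $x\in K_{s+1}\setminus K_s$ \emph{$r$-thick} if, for some integer $r'\ge r$, the trajectories sampled at step $s$ that visit $x$ cover more than $d^2r'^3$ sites of $B_1(x,r')$. By Lemma \ref{A2} and $|K_t|\le(2d+1)|V_t|$,
\begin{equation}\label{thick}
\IP_H[\text{some site of $K_t\setminus K$ is $r$-thick}]\le c(j)\,r^{-j}\,\IE_H[|V_t|].
\end{equation}
Suppose that no such site is $r$-thick. If $r\ge2|H|+t+|V_t|$, then for $r'\geq r$ the new trajectories cover at most $(2d+1)r\cdot d^2(3r')^3\le\frac12d^4rr'^3$ sites of $B_1(0,r')$. Hence $|H_t|\le r$. In the same way,
\begin{equation}\label{groupsize}
|H^y_N|\le r\qquad\text{if }r\ge\max(v_0,m,|V^y_N|).
\end{equation}
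With \eqref{volume}, this bounds the moments of $|H_t|$, of $\max_y|H^y_N|$ and of the number of sites $y$. Now apply the bound on $|H_t|$ to each exploration $y$, conditionally on $\mathcal F_N$.
\end{proof}

\begin{proposition}\label{split}
Let $H$ be a history and $N\le t\le2T$.
\begin{itemize}
\item[(i)] If $t\ge|H|^{40}$ and $t-N+m\ge t^\eps$, then $\IP_H[\sigma=t+1]\le t^{-L}$.
\item[(ii)] If $N\ge|H|^{40}$ and $m=\lceil N^\eps\rceil$, then $\IP_H[\max_y|H^y_N|>v_0\vee m^C]\le N^{-L}$.
\item[(iii)] If $m=0$, $t\le d^{1/4}$, and either $N\ge|H|^{40}$ or $H=H^0$, then $\IP_H[\sigma\le t]\le(|H|+t)^C/d$.
\end{itemize}
\end{proposition}

\begin{proof}
For $|H|^{40}\le t\le2T$, put
\[
\widetilde V=V+\cN_t,\qquad\cM=\{x:\ g(x')>t^{-2L}\text{ for some }x'\in B_1(x,2)\},\qquad Y=(\widetilde V+\cM)\cup\overline{A\cap B_1(0,3t)} .
\]
By \eqref{rw2}, $|\cM|\le cd^2t^{4L}$ and $|Y|\le d^6t^{4L+C}$. We show that each of the following three statements fails with probability at most $\frac13t^{-L}$.
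\begin{itemize}
\item[(a)] No vertex of a generation in $[\sqrt t,t]$ belongs to $Y$.
\item[(b)] If (a) holds, $z\in Z_t$, $z'\in V_t$ and $z-z'\in\cM$, then $z$ and $z'$ have a common ancestor fewer than $t^\eps$ generations above $z$.
\item[(c)] No trajectory of $\omega$, or of $\omega^y$ with $y\in V_t$, visits two sites $x,x'$ of $\overline{V_t}$ with $g(x-x')\le t^{-2L}$.
\end{itemize}

For (a), let $M=\lceil t^{1/20}\rceil$ and $U=V+\cN_M$, so that $|U|\le cM^7$. Consider an ancestral line that visits $Y$ at a time in $[\sqrt t,t]$. It starts in $U$ and visits $U$ at most $|U|$ times. Before time $(|U|+1)M<\sqrt t$ it therefore has a visit to $U$ that is followed by $M$ sites outside $U$. Take the subpath that begins with these $M$ sites and stops just before the next visit to $Y$. It joins $\overline U$ to $\overline Y$. Its first $M$ sites are $M$-apart from $V$ and its other sites are $t$-apart from $V$, so \eqref{inter} holds by \eqref{apart}. By Lemma \ref{bk} and Proposition \ref{circuits}, (a) fails with probability at most
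\[
e\,|\overline U|\,|\overline Y|\sum_{M\le n\le t}q(n)\le t^{4L+C-a/20}.
\]

For (b), note that $z'\notin\widetilde V$, since $z\notin Y$. Follow the ancestral lines of $z$ and $z'$ backward for as long as they stay outside $\widetilde V$. By (a), that of $z$ has at least $t/2$ sites. If the two lines are disjoint, they form a circuit of size in $[t/2,2t]$. Its starting points are neighbors of $\widetilde V$ and its other jump lies in $\cM$. If they merge at least $t^\eps$ generations above $z$, the tree path from $z$ to $z'$ is a circuit of size in $[t^\eps,2t]$ with jump in $\cM$. Its root is joined to a neighbor of $\widetilde V$ by the line of $z$. In both cases all the sets involved are $t$-apart from $V$. By Lemma \ref{bk}, Proposition \ref{circuits} and, in the second case, \eqref{reroot}, the total probability is at most $t^{4L+C-a\eps/4}$.

For (c), we replace $V_t$ by $\cC_t(K,V)$, which decreases with $\omega$. The Mecke formula, \eqref{pair} and \eqref{volume} bound the expected number of offending trajectories by $d^3t^{C-2L}$. In view of \eqref{param} and $t\ge d^{40\eps}$, all three bounds are at most $\frac13t^{-L}$.

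\medskip\noindent\emph{Proof of (i).} Assume (a), (b), (c) and $\sigma=t+1$. Take $y,x$ as in Lemma \ref{crit}, and $z\in Z^y_t$ with $|x-z|_1\le1$. By (a), $x\notin A$. Every $x'\in F^y_{t+1}$ is within distance $1$ of some $z'\in V_t$ that is neither $y$ nor a descendant of $y$. A common ancestor of $z$ and $z'$ would be more than $t-N+m\ge t^\eps$ generations above $z$. So (b) gives $z-z'\notin\cM$, that is, $g(x-x')\le t^{-2L}$. Thus $x\notin F^y_{t+1}$, and by (c) no trajectory of $\omega$ or $\omega^y$ visits both $x$ and $F^y_{t+1}$. This excludes (I) and (II).

\medskip\noindent\emph{Proof of (ii).} Take $t=N$ and assume (a). By \eqref{volume} there is a numerical integer $C_1$ with $\IP[|\cC_m(0)|>m^{C_1}]\le c(j)m^{-j}$ for all $j$. Suppose that $|V^y_N|>m^{C_1}$ for some $y$. Take a subtree of $V^y_N$ rooted at $y$ with $m^{C_1}+1\le N$ sites, together with the ancestral line of $y$ after its last visit to $\widetilde V$. This set is $N$-apart from $V$. By Lemma \ref{bk} and \eqref{reroot}, its existence has probability at most $c(j)\,d\,N^Cm^{-j/4}$. Take $j$ large in terms of $b$, and conclude with \eqref{thick} and \eqref{groupsize} for $r=v_0\vee m^{C_1}$.

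\medskip\noindent\emph{Proof of (iii).} We bound the alternatives of Lemma \ref{crit} up to time $t$. The probability that (I) occurs with $x\in A$ is $0$ if $H=H^0$. Otherwise it is at most $\sum_{s\ge N}s^{-L}\le1/d$, by (a).

In (II), a trajectory of $\omega^y$ visits a vertex $x$, and also a site different from $x$ within distance $1$ of some $z'\in V_t\setminus\{x\}$. The $\omega^y$ are independent of $V_t$. So the probability is at most $2u\,\IE_H[|V_t|^3]\sup_{x\ne0}\bar g(x)$, which has the required order by \eqref{rw2}.

It remains to treat (I) with $x\in O^y_s$ for some $s\le\sigma\wedge t$. Let $O^y$ be the union of $K_N$, of the ranges of the trajectories sampled before time $N$, and of the sets $K^{y'}_t\cup A^{y'}_t$ for $y'\ne y$. It contains $O^y_s$. Given $\mathcal F_N$, it is independent of exploration $y$, which starts from a translate of $H^0$. By \eqref{short}, the probability in question is at most
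\[
2\,\IE_H\Big[\sum_{y\in Z_N}\sum_{x\in O^y}g^*(x-y)\Big].
\]
Since $K_N\subseteq\overline{V_{N-1}}$ and $y\notin V_{N-1}$, the sites of $K_N$ contribute at most $c|V_N|/d$ for each $y$. By \eqref{short}, the conditional mean of the contribution of $K^{y'}_t$ is at most $\bar g(y-y')+2(\bar g*g^*)(y-y')\le c/d$.

Any other site $x\in O^y$ lies on a sampled trajectory through a tested site different from $x$. For the trajectories sampled before time $N$, replace $V_N$ by $\cC_N(K,V)$ and use the Mecke formula as in (c). Their total contribution is at most $2u\,\IE^K[|\cC_N(K,V)|^2]\sup(\bar g*g^*)$. The same argument applies to each exploration $y'$, conditionally on $\mathcal F_N$. By \eqref{rw2} and \eqref{volume}, the sum of all these terms is at most $(|H|+t)^C/d$.
\end{proof}

\section{The convolution equation}\label{s4}

In this section we turn the splitting into an exact equation, remove the assumption \eqref{HT}, and prove Theorem \ref{second}. Convolutions now act on functions $f_n(x)$ of time $n\ge0$ and space. We write $\delta_{n,x}$ for unit masses, $\delta=\delta_{0,0}$ and $\mathsf D=\sum_xD(x)\delta_{1,x}$. We use the submultiplicative norms
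\[
\|f\|_T=\sum_{n\le T}\sum_x(1+n)^b|f_n(x)|,\qquad T\le\infty .
\]

\begin{proposition}\label{expansion}
There are functions $\Pi$ and $\eta$, vanishing unless $n\ge2$ and $|x|_1\le n$, whose values are continuously differentiable in $u\in I$, such that
\begin{equation}\label{OZ}
\tau=\delta+\eta+J*\tau,\qquad\text{where }J=\lambda\mathsf D+\Pi .
\end{equation}
At every $u\in I$ at which \eqref{HT} holds,
\begin{equation}\label{bounds}
\|\Pi\|_{2T}\le d^{-4/5},\qquad\|\eta\|_{2T}\le d^{-4/5},\qquad\|\partial_u\Pi\|_{2T}\le d^{-3/10}.
\end{equation}
\end{proposition}

\begin{proof}
For a history $H$ put $\tau(H)_n(x)=\IP_H[x\in Z_n]$, so that $\tau(H^0)=\tau$. We assign a splitting to each history:
\[
(N,m)=\begin{cases}
(1,\,0)&\text{if }H=H^0,\\
(|H|^{40},\,0)&\text{if }H\ne H^0\text{ and }|H|\le v_0^2,\\
(|H|^{40},\,\lceil|H|^{40\eps}\rceil)&\text{if }|H|>v_0^2 .
\end{cases}
\]
If $f$ assigns a space-time function to each history, define
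\begin{equation}\label{R}
\cR f(H)=\IE_H\Big[\sum_y\delta_{N,y}*f(H^y_N-y)\Big]+\IE_H\Big[\delta_{\sigma,0}*f(H_\sigma)-\sum_y\delta_{\sigma,y}*f(H^y_\sigma-y);\ \sigma<\infty\Big].
\end{equation}
Between times $N$ and $\sigma-1$ the original exploration is the union of the split ones. The Markov property at times $N$ and $\sigma$ therefore gives
\begin{equation}\label{step}
\tau(H)=s(H)+\cR\tau(H),\qquad s(H)_n=\tau(H)_n1_{\{n<N\}} .
\end{equation}

Define $\pi(H)$ and $\eta(H)$ by $\pi(H^0)=\delta$, $\eta(H^0)=0$, and
\begin{equation}\label{recursion}
\pi(H)=\cR\pi(H),\qquad\eta(H)=s(H)+\cR\eta(H)\qquad\text{for }H\ne H^0 .
\end{equation}
Every term of \eqref{R} shifts time by at least $1$, so this is a recursion in $n$. The values at time $n$ are supported in $B_1(0,|H|+n)$ and are bounded in terms of $n$, $d$ and $|Z|$. By induction on $n$,
\begin{equation}\label{mixing}
\tau(H)=\eta(H)+\pi(H)*\tau .
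\end{equation}
Insert this in \eqref{step} for $H=H^0$. We obtain \eqref{OZ} with $\eta=\cR\eta(H^0)$ and $J=\cR\pi(H^0)$. The first term of \eqref{R} contributes $\lambda\mathsf D$ to $J$ and nothing to $\eta$, and the second term gives $\Pi$ and $\eta$. They are supported in $\{|x|_1\le n\}$ because active sites move by one step per unit of time.

Up to time $t$, the coupled explorations are built from successive Poisson samples, on predictable sets whose measure is bounded in terms of $t$, $d$ and $|Z|$. Differentiating an expectation in $u$ thus inserts the factor $\Sigma_t$ obtained by summing, over these samples, the number of points divided by $u$ minus the $\nu$-measure of the set. By induction on $n$, all values in \eqref{recursion} are continuously differentiable in $u$.

From now on assume \eqref{HT}. At each step the number of sampled trajectories is conditionally Poisson, with mean at most $2du$ times the number of active sites in all explorations. So by \eqref{mom}, $\Xi_t=1+d^{-1/2}|\Sigma_t|$ satisfies
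\[
\IE_H[\Xi_t^{20}]^{1/20}\le(|H|+t)^C\qquad\text{for }t\le2T.
\]
Put $\Psi(H^0)=1$ and $\Psi(H)=|H|^Q$ otherwise. As with sizes, $\Psi(H^y_t)$ is evaluated after translation by $-y$. We claim that
\begin{align}
(1+N)^b\,\IE_H\Big[\Xi_N\sum_y\Psi(H^y_N)\Big]&\le\tfrac14\Psi(H)\qquad\text{if }H\ne H^0\text{ and }N\le2T,\label{L1}\\
\sum_{t\le2T}(1+t)^b\,\IE_H\Big[\Xi_t\Big(\Psi(H_t)+\sum_y\Psi(H^y_t)\Big);\ \sigma=t\Big]&\le d^{-4/5}\qquad\text{for all }H.\label{L2}
\end{align}

If $m=0$, then $\Psi(H^y_N)=1$ and the left side of \eqref{L1} is at most $N^{b+C}$. If $m>0$, then $v_0\vee m^C\le|H|^{1/2}$. Proposition \ref{split}(ii), \eqref{mom} and H\"older's inequality then bound it by $N^{b+C}|H|^{Q/2}+N^{CQ-9L/10}$. Since $N=|H|^{40}$ and $Q=b^2$, \eqref{L1} follows.

By \eqref{mom} and H\"older's inequality, the $t$-th term of \eqref{L2} is at most
\[
(|H|+t)^{CQ}\,\IP_H[\sigma=t]^{9/10}.
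\]
Proposition \ref{split}(i) applies to all $t>N$ when $m>0$, and to all $t>3v_0^{80}$ when $m=0$. These terms sum to at most $1/d$. When $m=0$, Proposition \ref{split}(iii) bounds the sum of the remaining terms by $v_0^{CQ}d^{-9/10}\le d^{C/b-9/10}$. This proves \eqref{L2}.

Finally, for $H\ne H^0$, \eqref{volume} gives $\|s(H)\|_{2T}\le N^{b+C}\le\frac14\Psi(H)$. We insert this, \eqref{L1} and \eqref{L2} in \eqref{recursion} and in its derivative, and argue by induction on the time horizon. We find that for all $H$,
\begin{equation}\label{pibound}
\|\pi(H)\|_{2T}\le\Psi(H),\qquad\|\eta(H)\|_{2T}\le\Psi(H),\qquad\|\partial_u\pi(H)\|_{2T}\le\sqrt d\,\Psi(H).
\end{equation}
Then \eqref{L2} for $H=H^0$ gives \eqref{bounds}.
\end{proof}

Since $\tau$ is invariant under the lattice symmetries fixing $0$, we may average $\Pi$ and $\eta$ over them without affecting \eqref{OZ} or \eqref{bounds}. We do so whenever we take Fourier transforms. We write $\widehat f(\zeta,k)=\sum_n\zeta^n\widehat f_n(k)$, and
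\[
\Lambda_T(u)=\sum_{n\le T}\widehat J_n(0),\qquad h_T=d^{-1/2}T^{-2}.
\]
For symmetric $f\ge0$ one has $\sum_xf(x)(1-\cos k\cdot x)\le\frac{|k|^2}{2d}\sum_x|x|^2f(x)$, and also $|k|^2/d\le\frac{\pi^2}2(1-\widehat D(k))$. Hence, for $|\zeta|\le1$ and $0\le r\le1$,
\begin{equation}\label{taylor}
\Big|\sum_{n\le T}r^n\big(\widehat\Pi_n(0)-\zeta^n\widehat\Pi_n(k)\big)\Big|\le C\,\|\Pi\|_T\,\big(|1-\zeta|+1-\widehat D(k)\big).
\end{equation}

\begin{lemma}\label{fourier}
If $u\in I$, $\|\Pi\|_T\vee\|\eta\|_T\le d^{-4/5}$ and $\Lambda_T(u)\le1+h_T$, then \eqref{HT} holds.
\end{lemma}

\begin{proof}
Truncate $J$ and $\eta$ at time $T$, and let $r=1-4h_T$. For $n\le T$, $r^n\widehat\tau_n(k)$ is the coefficient of $\zeta^n$ in
\begin{equation}\label{ratio}
\frac{1+\widehat\eta(r\zeta,k)}{1-\widehat J(r\zeta,k)},
\end{equation}
and $r^{-n}\le2$. Since $\lambda\ge\frac12$, we have $\widehat J(r,0)\le1$. Translating $k$ by $(\pi,\dots,\pi)$ only changes the signs of $\widehat D(k)$ and $\widehat\tau_n(k)$, so we may assume that $\widehat D(k)\ge0$.

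For $|\zeta|\le1$, the number $1-\zeta\widehat D$ has nonnegative real part and modulus at least $\frac13(|1-\zeta|+1-\widehat D)$. By \eqref{taylor}, $1-\widehat J(r\zeta,k)$ differs from $1-\widehat J(r,0)+\lambda r(1-\zeta\widehat D)$ by at most $Cd^{-4/5}(|1-\zeta|+1-\widehat D)$. Therefore
\[
|1-\widehat J(r\zeta,k)|\ge\tfrac1{10}\big(|1-\zeta|+1-\widehat D(k)\big).
\]
Cauchy's estimate on the circle $|\zeta|=n/(n+1)$ gives $\widehat\tau_n(0)\le Cn$. The $b$-th derivative of \eqref{ratio} along the unit circle is at most $c(1-\widehat D(k))^{-b-1}$. Integrating by parts $b$ times gives the second bound in \eqref{HT}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Write $I=[u_1,u_+]$. We construct levels $u_1\le u_2\le u_4\le\cdots$ in $I$ such that $\Lambda_T(u_T)=1+h_T$, and such that the bounds \eqref{bounds} hold in the norm $\|\cdot\|_T$ on $[u_T,u_+]$. For $T=1$ this is the definition of $I$.

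Suppose that it holds for $T$. On $[u_T,u_+]$ we have $\Lambda_T'\le\lambda'+d^{-3/10}<0$, so that $\Lambda_T\le1+h_T$. By Lemma \ref{fourier}, \eqref{HT} holds on this interval, and Proposition \ref{expansion} gives \eqref{bounds} in the norm $\|\cdot\|_{2T}$. Moreover,
\[
\Lambda_{2T}(u_T)\ge1+h_T-d^{-4/5}T^{-b}\ge1+h_{2T},\qquad\Lambda_{2T}(u_+)<1 ,
\]
so that $u_{2T}$ exists.

Let $u_c=\lim_Tu_T$. On $[u_c,u_+]$, \eqref{HT} holds for every $T$, and \eqref{bounds} holds in the norm $\|\cdot\|_\infty$. The function $\Lambda(u)=\widehat J(1,0)$ is continuously differentiable there, with $\Lambda'=\lambda'+O(d^{-3/10})$ and $\Lambda(u_c)=1$. Letting $\zeta\uparrow1$ in
\begin{equation}\label{gf}
\widehat\tau(\zeta,k)=\frac{1+\widehat\eta(\zeta,k)}{1-\widehat J(\zeta,k)}
\end{equation}
at $k=0$, we see that $\sum_n\widehat\tau_n(0)$ is finite for $u_c<u\le u_+$ and infinite for $u=u_c$. The first fact shows that $u_*\le u_c$, and the second, with \eqref{sharp}, shows that $u_c\le u_*$. Thus $u_c=u_*$.

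It follows that $\lambda(u_*)=1+O(d^{-4/5})$. This gives the stated value of $2d\,\IP[0\in\cV^{u_*}]$, and shows that $u_*+\frac12\le u_+$. For $u_*<u\le u_+$, \eqref{taylor} gives
\[
1-\widehat J(1,k)=\big(1+O(d^{-3/10})\big)\big[\lambda(u_*)-\lambda(u)+\lambda(u)(1-\widehat D(k))\big],
\]
and \eqref{infra} follows from \eqref{gf}. Evaluating \eqref{gf} and its derivatives at $(\zeta,k)=(1,0)$, we find that as $u\downarrow u_*$,
\begin{equation}\label{chi}
\chi(u)\sim\frac{1+\widehat\eta(1,0)}{|\Lambda'(u_*)|\,(u-u_*)},\qquad\xi(u)^2\sim\frac{\sum_{n,x}|x|^2J_n(x)}{|\Lambda'(u_*)|\,(u-u_*)},\qquad\sum_nn\,\widehat\tau_n(0)\le c\,\chi(u)^2 .
\end{equation}
Both numerators are evaluated at $u_*$, and are close to $1$.

Let now $u\ge1$ be arbitrary and $u'>u_*$. On a set of $\nu$-measure $1$, the Poisson law of level $u'$ has relative entropy at most $(u'-u)^2$ with respect to that of level $u$. The exploration from $H^0$ samples sets of total measure at most $2d|\cC|$. By the chain rule, the relative entropy of its laws at the two levels is at most $2d\chi(u')(u'-u)^2$. Relative entropy dominates the squared Hellinger distance. So for every function $Y$ of $\cC$ with values in $[0,1]$,
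\begin{equation}\label{entropy}
\IE^0_u[Y]\le2\,\IE^0_{u'}[Y]+4d\,\chi(u')\,(u'-u)^2 .
\end{equation}
With $u=u_*$, $u'=u_*+n^{-1/2}$, Markov's inequality and \eqref{chi}, this yields
\begin{equation}\label{tailub}
\IP^0_{u_*}[|\cC|\ge n]\le c(d)\,n^{-1/2}.
\end{equation}
With $u_*-\frac12\le u<u_*$, $u'=2u_*-u$ and $Y=1\{|\cC|=\infty\}$, it yields the last claim of the theorem. For smaller $u$ that claim is trivial.
\end{proof}

\section{Denouement}\label{s5}

We now prove Theorem \ref{main}. Here $u=u_*$, so that all previous estimates hold for every $T$. Constants $c$ and $O(\cdot)$ may now depend on $d$ and on the test function, but $C$ remains numerical. We write $\IE$ for $\IE_{H^0}$.

\begin{proof}[Proof of Theorem \ref{main}]
The cluster is finite by \eqref{tailub}.

\medskip\noindent\emph{Step 1: first moments.} Put
\[
\bar n=\sum_nn\widehat J_n(0),\qquad\alpha=\frac{1+\widehat\eta(1,0)}{\bar n},\qquad\kappa=\frac1{d\,\bar n}\sum_{n,x}|x|^2J_n(x).
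\]
These numbers are positive by \eqref{bounds}. We have $1-\widehat J(\zeta,0)=(1-\zeta)\sum_n\zeta^n\sum_{s>n}\widehat J_s(0)$. The last power series is within $O(d^{-4/5})$ of the constant $1$ in the $\ell^1$-norm with weight $(1+n)^{b-1}$, so it is invertible in the corresponding algebra. By \eqref{gf},
\begin{equation}\label{mass}
\widehat\tau_n(0)=\alpha+O(n^{1-b}).
\end{equation}
Also by \eqref{gf}, $R^{-2}\widehat\tau(e^{-z/R^2},k/R)\to\alpha/(z+\kappa|k|^2/2)$ when $\operatorname{Re}z=1$. By L\'evy's continuity theorem, on bounded time intervals,
\begin{equation}\label{clt}
R^{-2}\sum_{n,x}\tau_n(x)\,\delta_{(n/R^2,\,x/R)}\ \longrightarrow\ \alpha\,dt\,P_t(0,dx)\qquad\text{weakly}.
\end{equation}

We need a version of \eqref{mixing} that keeps track of descendants. For a vertex $x$, let $\cT_x$ be the embedded tree formed by $x$ and its descendants, translated by $-x$. Let $\bt(H)_n(x)$ be the measure $\IP_H[x\in Z_n,\ \cT_x\in\cdot\,]$, and let $\bt=\bt(H^0)$. For such measure-valued functions, $\|\cdot\|_\infty$ is defined using total variation.

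The identity \eqref{step} holds for $\bt(H)$, with the same $\cR$ and with a new source term. This term is the expected contribution of the vertices of the original exploration in generations before $\sigma$, minus that of the split explorations in generations $N,\dots,\sigma-1$. On $\{\sigma=\infty\}$, the generations from $N$ on cancel. So the norm of the source is at most
\[
(1+N)^b\,\IE_H[|V_N|]+2\,\IE_H\big[(1+\sigma)^b|V_\sigma|;\ \sigma<\infty\big].
\]
By \eqref{volume} and \eqref{L2}, this is finite, and at most $\frac12\Psi(H)$ when $H\ne H^0$. Repeating the proof of Proposition \ref{expansion}, we obtain
\begin{equation}\label{treemix}
\bt(H)=\be(H)+\pi(H)*\bt,\qquad\|\be(H)\|_\infty\le\Psi(H),
\end{equation}
and $\bt=\be+J*\bt$ with $\|\be\|_\infty<\infty$. Here $J$ and $\eta$ are not symmetrized. Since $(\delta-J)*\tau=\delta+\eta$ is invertible, it follows that
\begin{equation}\label{treef}
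\bt=\tau*\mathbf f,\qquad\text{where }\mathbf f=(\delta+\eta)^{-1}*\be\text{ has finite norm}.
\end{equation}
Moreover, $\mathbf f$ is supported in $\{|x|_1\le n\}$.

\medskip\noindent\emph{Step 2: an approximate branching property.} Let $\phi\ge0$ be bounded and Lipschitz, and assume for now that it vanishes for $t\ge t_\phi$, where $t_\phi\ge1$. Put $\phi_R(n,x)=R^{-4}\phi(n/R^2,x/R)$. For a vertex $z$, let
\[
\psi_z=1-\exp\Big(-\sum\phi_R(n,x)\Big),
\]
where the sum runs over $z$ and its descendants $x$, and $n$ is the generation of $x$. Let $w_R(n,x)$ be the value of $R^2\,\IE[\psi_0]$ for the test function $\phi_R(n+\cdot,x+\cdot)$. By \eqref{mass}, $w_R$ is bounded, vanishes for $n\ge t_\phi R^2$, and satisfies
\begin{equation}\label{lip}
|w_R(n,x)-w_R(n',x')|\le c\,\big(|n-n'|/R^2+|x-x'|/R\big).
\end{equation}
All estimates below are uniform over such shifts of the test function.

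Let $\ell=\lfloor R^{1/\sqrt b}\rfloor$. For large $R$ we then have $\ell^C\le R^{1/2}$ and $\ell^{b-C}\ge R^{10}$. Write $Z_t(z)$ for the set of descendants of $z$ in generation $t$. Let $n\le t_\phi R^2$ and $n\le t\le n+3\ell$, and split the exploration at time $N=t+\ell$ with $m=\lceil N^\eps\rceil\le\ell$. Outside an event of probability $O(R^{-b})$, the following hold:
\begin{itemize}
\item every vertex of generation at most $2t_\phi R^2$ has at most $\ell^C$ descendants in the next $5\ell$ generations, by \eqref{volume} and \eqref{reroot};
\item $\sigma=\infty$, and all split histories have $\Psi\le\ell$, by Proposition \ref{split}(i) and (ii).
\end{itemize}
By \eqref{mom} and the Cauchy--Schwarz inequality, this exceptional event contributes $O(R^{-10})$ to each expectation below, and we ignore it. Each split exploration descends from a single vertex of $Z_t$. We may therefore treat the descendants of distinct vertices of $Z_t$ as conditionally independent given $\mathcal F_N$.

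Let $H$ be a history with $\Psi(H)\le\ell$, and put $\bar\pi(H)=\sum_{s,x}\pi(H)_s(x)$. By \eqref{mixing}, \eqref{pibound} and \eqref{mass},
\begin{equation}\label{count}
\IE_H[|Z_s|]\le c\ell\quad\text{for all }s,\qquad\IE_H[|Z_s|]=\alpha\bar\pi(H)+O(\ell^{2-b})\quad\text{for }s\ge\ell .
\end{equation}
Now $\psi_x$ is at most $cR^{-4}$ times the number of vertices of $\cT_x$ born before time $t_\phi R^2$. Conditional independence, \eqref{count} and \eqref{mass} thus give, for $j=1,2,3$,
\begin{equation}\label{upper}
\IE\Big[\sum_{y\in Z_n}\ \sum_{\text{distinct }x_1,\dots,x_j\in Z_t(y)}\psi_{x_1}\cdots\psi_{x_j}\Big]=O(\ell^CR^{-2j}).
\end{equation}
If $z$ is a vertex born at most $3\ell$ generations before $t$, Bonferroni's inequality gives
\begin{equation}\label{bonf}
\Big|\psi_z-\sum_{x\in Z_t(z)}\psi_x\Big|\le\sum_{\text{distinct }x,x'\in Z_t(z)}\psi_x\psi_{x'}+O(\ell^CR^{-4}).
\end{equation}
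In particular, \eqref{upper} with $n=0$ shows that $\IE[\sum_{x\in Z_s}\psi_x]=R^{-2}w_R(0,0)+O(\ell^CR^{-4})$ for $s\le\ell$.

Consider a split exploration with history $H$ that descends from $y\in Z_n$, and look at it $\ell$ generations after the splitting. We apply the last formula to the shifted test functions appearing in \eqref{treemix}. The term $\be(H)_\ell$ and the part of $\pi(H)$ after time $\ell$ have mass at most $\ell^{1-b}$. The shifts are of order $\ell$, so \eqref{lip} and \eqref{count} give
\begin{equation}\label{linear}
\IE_H\Big[\sum_{x\in Z_\ell}\psi_x\Big]=\frac{\bar\pi(H)\,w_R(n,y)}{R^2}+O(\ell^CR^{-3})=\frac{w_R(n,y)}{\alpha R^2}\,\IE_H[|Z_\ell|]+O(\ell^CR^{-3}).
\end{equation}

\medskip\noindent\emph{Step 3: the limiting equation.} We have the telescoping identity
\[
\psi_0=\sum_n\sum_{y\in Z_n}\Big(\psi_y-\sum_{y'\text{ child of }y}\psi_{y'}\Big),
\]
and $1-\psi_y=e^{-\phi_R(n,y)}\prod_{y'}(1-\psi_{y'})$. We expand the product to second order, and bound the remainder by \eqref{upper}. This gives
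\begin{equation}\label{tele}
w_R(0,0)=R^2\sum_{n,y}\tau_n(y)\phi_R(n,y)-R^2\sum_n\IE\Big[\sum_{y\in Z_n}\sum_{\{y',y''\}}\psi_{y'}\psi_{y''}\Big]+O(\ell^CR^{-2}),
\end{equation}
where $\{y',y''\}$ runs over unordered pairs of distinct children of $y$.

Let $\Theta_s(\cT)$ be the number of unordered pairs in generation $s$ of a tree $\cT$ that descend from distinct children of the root. We cap it at $s^C$, with $C$ so large that, for $2\ell\le s\le5\ell$, the cap only matters on the exceptional event.

Take $s=2\ell+1$. By \eqref{bonf} and \eqref{upper}, replacing $\psi_{y'}$ and $\psi_{y''}$ by the sums of $\psi_x$ over their descendants in generation $n+s$ changes the expectation in \eqref{tele} by $O(\ell^CR^{-6})$. We then split at time $n+1+\ell$, and use conditional independence and \eqref{linear}. The expectation becomes
\[
\alpha^{-2}R^{-4}\,\IE\Big[\sum_{y\in Z_n}w_R(n,y)^2\,\Theta_s(\cT_y)\Big]+O(\ell^CR^{-5}).
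\]
Put $\beta_s=\sum_{n,x}\int\Theta_s\,d\mathbf f_n(x)$. We sum over $n$, and use \eqref{treef} and \eqref{lip}. Then \eqref{tele} turns into
\begin{equation}\label{discrete}
w_R(0,0)=R^{-2}\sum_{n,y}\tau_n(y)\Big[\phi(n/R^2,y/R)-\beta_s\,\alpha^{-2}w_R(n,y)^2\Big]+O(\ell^C/R).
\end{equation}
The same holds after any shift of the origin.

Next we show that $\beta_s$ converges. For $2\ell+1\le s\le4\ell+2$ and $n=\lfloor R^2\rfloor$, \eqref{treef} and \eqref{mass} give
\[
\IE\Big[\sum_{y\in Z_n}\Theta_s(\cT_y)\Big]=\alpha\beta_s+O(\ell^C/R^2).
\]
Splitting at time $n+1+\ell$ and using \eqref{count}, we see that the left side varies by $O(\ell^{C-b})$ over this range of $s$. So $\beta_s$ varies by $O(1/\ell)$ over it. As $\ell$ is an arbitrary large integer, $\beta_s$ converges to some $\beta\ge0$.

By \eqref{lip}, the functions $w_R(\lfloor tR^2\rfloor,\lfloor xR\rfloor)/\alpha$ are precompact for locally uniform convergence. By \eqref{clt} and \eqref{discrete}, every limit point solves \eqref{mild}, and by Gronwall's lemma the solution is unique. Thus $w_R(0,0)\to\alpha v(0,0)$. On the other hand, \eqref{tailub} gives $w_R(0,0)\le c(d)(\sup\phi)^{1/2}$. The limit is therefore not linear in $\phi$, and so $\beta>0$. This proves \eqref{limit} when $\phi$ vanishes for large $t$.

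\medskip\noindent\emph{Step 4: general test functions.} For $t\ge1$, let $Y$ be the minimum of $1$ and $R^{-4}|\{x\in\cC:d_\cC(x)\ge tR^2\}|$. Apply \eqref{entropy} with $u'=u_*+hR^{-2}$, where $h=t^{-1/3}$. By the last bound in \eqref{chi}, for large $R$,
\[
R^2\,\IE^0_{u_*}[Y]\le\frac{c}{h^2t}+ch=2ct^{-1/3}.
\]
We may thus cut off $\phi$ at a large time $t$, uniformly in $R$. Monotone convergence under $\mathbf N$ gives \eqref{limit} in general.

For a constant test function $\phi=s$, \eqref{mild} gives $\mathbf N[1-e^{-s\langle\mu,1\rangle}]=\sqrt{s/\beta}$. Hence $\IE^0_{u_*}[1-e^{-s|\cC|}]\sim\alpha\sqrt{s/\beta}$ as $s\downarrow0$, and \eqref{tail} follows from Karamata's Tauberian theorem.

Finally, apply \eqref{limit} to $\phi+1$ and to $\phi$, and subtract. This shows that the Laplace functionals of the finite measures $R^2(1-e^{-\langle m,1\rangle})\,\IP^0_{u_*}[\mu_R\in dm]$ converge to that of $\alpha(1-e^{-\langle m,1\rangle})\,\mathbf N[\mu\in dm]$. These measures therefore converge weakly. Since $\mathbf N[\langle\mu,1\rangle=1]=0$, the conditional laws converge as claimed.
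\end{proof}

\begin{remark}\label{open}
(1) One expects Theorem \ref{main} to hold for all $d>6$. Our argument spends powers of the scale freely and cannot come close to this range. It says nothing about the critical point in low dimension.

(2) The convergence in Theorem \ref{main} is that of measures. We do not prove convergence of the cluster as a compact set or as a metric space, nor the one-arm exponent, nor pointwise asymptotics for $G_{u_*}(x)$. Below $u_*$ we only prove the upper bound on the percolation probability, and a matching linear lower bound remains to be shown.
\end{remark}

\appendix
\section{Appendix}

We prove here the two random walk estimates used above.

\begin{lemma}\label{A1}
The bounds \eqref{rw1} and \eqref{rw2} hold.
\end{lemma}

\begin{proof}
Under $dk$, $\widehat D$ is the average of $d$ independent bounded symmetric variables. This gives the second bound in \eqref{rw1}. By symmetry, $\int(1-|\widehat D|)^{-j}\le2\int(1-\widehat D)^{-j}$. The function $1-\widehat D$ is the average of the $d$ analogous functions obtained by omitting one coordinate. By convexity the last integral is thus nonincreasing in $d$, and it is finite for $d=2j+1$. This gives the first bound.

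Since $g=\delta_0+D*g$, we have $g^*\le D*g$ and $\bar g\le(\delta_0+2dD)*D*g$. Parseval's identity, the Cauchy--Schwarz inequality and \eqref{rw1} give $\sum\bar g^2\le c$ and $D^{*4}*g*g\le c/d^2$. By direct counting, $D\le1/2d$, $D^{*2}(0)=1/2d$, $D^{*2}(x)\le c/d^2$ for $x\ne0$, and $D^{*3}\le c/d^2$. Expanding with $g=\delta_0+D*g$, we obtain
\[
D*g\le c/d,\qquad D^{*2}*g(x)\le c/d^2\ \ (x\ne0),\qquad D^{*2}*g*g\le c/d,\qquad D^{*3}*g*g\le c/d^2 .
\]
The remaining bounds in \eqref{rw2} follow.
\end{proof}

\begin{lemma}\label{A2}
Let $u\in I$, and consider a Poisson process whose intensity is at most $u\nu$ restricted to $W_x$. For integers $r,j\ge1$, the probability that it covers more than $d^2r'^3$ sites of $B_1(x,r')$ for some integer $r'\ge r$ is at most $c(j)\,d^{-1}r^{-j}$.
\end{lemma}

\begin{proof}
The first three coordinates of simple random walk form a three-dimensional walk that moves with probability $3/d$ at each step. The expected time spent in $B_1(x,r')$ is therefore at most $cdr'^2$, from any starting point. By the Markov property, the $i$-th moment of this time is at most $c(i)(dr'^2)^i$. The restriction of $\nu$ to $W_x$ is dominated by the law of two independent walks started at $x$; see (1.25)--(1.26) of \cite{Sz11b}. So the $i$-th moment of the number of covered sites is at most $c(i)(udr'^2)^i$. Markov's inequality gives the bound $c(i)(u/dr')^i$. Take $i=j+2$ and sum over $r'\ge r$.
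\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} van den Berg, J. and Kesten, H. (1985). Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} \textbf{22} 556--569.

\bibitem{BR26} Blanc-Renaudie, A. (2026). Markovian renormalisation for percolation in high-dimension: Semi-decidability of mean field behavior. arXiv:2609.20764.

\bibitem{BH26} Blanc-Renaudie, A. and Hutchcroft, T. (2026). Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387.

\bibitem{CD} Cai, Z. and Ding, J. (2025). One-arm exponent of critical level-set for metric graph Gaussian free field in high dimensions. \emph{Probab. Theory Related Fields} \textbf{191}.

\bibitem{CT} \v{C}ern\'y, J. and Teixeira, A. (2013). Critical window for the vacant set left by random walk on random regular graphs. \emph{Random Structures Algorithms} \textbf{43} 313--337.

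\bibitem{CCHS} Chatterjee, S., Chinmay, P., Hanson, J. and Sosoe, P. (2026). Convergence of $k$-point functions in high dimensional percolation. arXiv:2604.08462.

\bibitem{DM} Dewan, V. and Muirhead, S. (2023). Upper bounds on the one-arm exponent for dependent percolation models. \emph{Probab. Theory Related Fields} \textbf{185} 41--88.

\bibitem{DPR} Drewitz, A., Pr\'evost, A. and Rodriguez, P.-F. (2023). Critical exponents for a percolation model on transient graphs. \emph{Invent. Math.} \textbf{232} 229--299.

\bibitem{DGRST} Duminil-Copin, H., Goswami, S., Rodriguez, P.-F., Severo, F. and Teixeira, A. (2023). Phase transition for the vacant set of random walk and random interlacements. arXiv:2308.07919.

\bibitem{DMPS} Duminil-Copin, H., Markar, A., Panis, R. and Slade, G. (2026). A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438.

\bibitem{Dy91} Dynkin, E. B. (1991). Branching particle systems and superprocesses. \emph{Ann. Probab.} \textbf{19} 1157--1194.

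\bibitem{EK} Elboim, D. and Kozma, G. (2026). Once-reinforced random walk in high dimensions. arXiv:2601.17972.

\bibitem{ES} Elboim, D. and Sly, A. (2022). Infinite cycles in the interchange process in five dimensions. arXiv:2211.17023.

\bibitem{HS90} Hara, T. and Slade, G. (1990). Mean-field critical behaviour for percolation in high dimensions. \emph{Comm. Math. Phys.} \textbf{128} 333--391.

\bibitem{HS00} Hara, T. and Slade, G. (2000). The scaling limit of the incipient infinite cluster in high-dimensional percolation. II. Integrated super-Brownian excursion. \emph{J. Math. Phys.} \textbf{41} 1244--1293.

\bibitem{HH} van der Hofstad, R. and Holmes, M. (2012). An expansion for self-interacting random walks. \emph{Braz. J. Probab. Stat.} \textbf{26} 1--55.

\bibitem{HS02} van der Hofstad, R. and Slade, G. (2002). A generalised inductive approach to the lace expansion. \emph{Probab. Theory Related Fields} \textbf{122} 389--430.

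\bibitem{HS03} van der Hofstad, R. and Slade, G. (2003). Convergence of critical oriented percolation to super-Brownian motion above $4+1$ dimensions. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{39} 413--485.

\bibitem{Hu22} Hutchcroft, T. (2022). On the derivation of mean-field percolation critical exponents from the triangle condition. \emph{J. Stat. Phys.} \textbf{189} 6.

\bibitem{LP} Last, G. and Penrose, M. (2018). \emph{Lectures on the Poisson Process}. Cambridge Univ. Press, Cambridge.

\bibitem{LG99} Le Gall, J.-F. (1999). \emph{Spatial Branching Processes, Random Snakes and Partial Differential Equations}. Birkh\"auser, Basel.

\bibitem{SS09} Sidoravicius, V. and Sznitman, A.-S. (2009). Percolation for the vacant set of random interlacements. \emph{Comm. Pure Appl. Math.} \textbf{62} 831--858.

\bibitem{Sz10} Sznitman, A.-S. (2010). Vacant set of random interlacements and percolation. \emph{Ann. Math.} \textbf{171} 2039--2087.

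\bibitem{Sz11a} Sznitman, A.-S. (2011). A lower bound on the critical parameter of interlacement percolation in high dimension. \emph{Probab. Theory Related Fields} \textbf{150} 575--611.

\bibitem{Sz11b} Sznitman, A.-S. (2011). On the critical parameter of interlacement percolation in high dimension. \emph{Ann. Probab.} \textbf{39} 70--103.

\bibitem{Te09} Teixeira, A. (2009). Interlacement percolation on transient weighted graphs. \emph{Electron. J. Probab.} \textbf{14} 1604--1628.

\end{thebibliography}
\end{document}
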